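\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\renewcommand{\phi}{\varphi}
\newcommand{\bcal}{\mathcal{B}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\ical}{\mathcal{I}}
\newcommand{\kcal}{\mathcal{K}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\rcal}{\mathcal{R}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Vol}{\operatorname{Vol}}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{mainprop}{{\sc Proposition}}
\newtheorem{lem}{{\sc Lemma}}[section]

\title[The constant in the lower bound for nodal sets]
{The best constant in the lower bound on the Hausdorff measure of nodal sets}
\author{Claude}
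\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $c_n$ be the largest constant such that, on every closed smooth Riemannian $n$-manifold $M$, an eigenfunction of eigenvalue $\lambda^2$ has nodal measure at least $(c_n-o(1))\lambda\Vol(M)$. We prove that $c_n$ has order $n^{-1/2}$, up to a power of $\log n$. In particular plane waves are far from extremal, and the lower bound in Yau's conjecture has no dimension-free form. The nearly extremal examples are eigenfunctions of the standard flat torus which are close to $1$ on almost all of its volume.
\end{abstract}

\maketitle

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\ge2$. For a real eigenfunction, $\Delta\phi_\lambda=-\lambda^2\phi_\lambda$, write $\ncal_{\phi_\lambda}=\{\phi_\lambda=0\}$. Sogge and Zelditch \cite{SZ} proved that $\hcal^{n-1}(\ncal_{\phi_\lambda})\ge C_g\lambda^{\frac74-\frac{3n}4}$, and Logunov \cite{L} raised the exponent to its optimal value $1$. This paper is about the constant. Let $c_n$ be the largest number such that
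$$\liminf_{\lambda\to\infty}\frac{\hcal^{n-1}(\ncal_{\phi_\lambda})}{\lambda\Vol(M)}\ge c_n$$
for every $(M,g)$ of dimension $n$ and every sequence of eigenfunctions.

\begin{maintheo}\label{MAIN}
There are absolute constants $C_1,C_2$ such that for all $n\ge2$,
$$\frac1{\sqrt{8\pi n}}\le c_n\le\frac{C_1(\log n)^{C_2}}{\sqrt n}.$$
The upper bound is realized by eigenfunctions of the flat torus $\T^n=(\R/2\pi\Z)^n$.
\end{maintheo}

The upper bound is the harder and less expected half. Plane waves give the ratio $1/\pi$ in every dimension, and the other familiar examples in \S\ref{EXAMPLES} give more. One might therefore guess that $c_n=1/\pi$, or at least that $\inf c_n>0$. Both guesses are false.

The lower bound holds in every ball of sufficiently many wavelengths. Put
$$\beta_n=\frac{\Gamma(\frac n2)}{\sqrt\pi\,\Gamma(\frac{n+1}2)},\qquad \kappa_n=\frac{1-\sqrt{1-1/n}}{\pi\beta_n}.$$
Here $\beta_n$ is the mean of $|x_1|$ on $S^{n-1}$. Watson's inequality $\Gamma(x+1)/\Gamma(x+\frac12)>\sqrt{x+1/4}$ \cite{Wa} and $\sqrt n+\sqrt{n-1}\le2\sqrt{n-1/2}$ give $\kappa_n>(8\pi n)^{-1/2}$.

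\begin{maintheo}\label{LOCAL}
For each $\epsilon>0$ there are $R=R(n,\epsilon)$ and $\lambda_0=\lambda_0(M,g,\epsilon)$ such that, if $\lambda\ge\lambda_0$, every geodesic ball $B$ of radius $R/\lambda$ satisfies
$$\hcal^{n-1}(\ncal_{\phi_\lambda}\cap B)\ge(\kappa_n-\epsilon)\,\lambda\Vol(B).$$
\end{maintheo}

We recall the earlier results. Yau \cite{Y} conjectured that $\hcal^{n-1}(\ncal_{\phi_\lambda})$ is comparable to $\lambda$, and Donnelly and Fefferman \cite{DF} proved this for analytic metrics. For smooth surfaces the lower bound is due to Br\"uning \cite{Br} and Yau, and Savo \cite{Sa} showed that $c_2\ge1/11$. For $n\ge3$, the exponent $\frac{3-n}2$ of \cite{CM,SZ2} preceded Logunov's theorem, whose constant is not explicit. The underlying estimate for harmonic functions was sharpened in \cite{LPS} and \cite{W}, again with unspecified constants. Smooth counterexamples to Yau's upper bound were recently given in \cite{O}.

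The proof of Theorem \ref{LOCAL} integrates the identity $\Delta\phi_\lambda/\phi_\lambda=-\lambda^2$ along lines. The following inequality says that $f''/f$ can have a negative mean only if $f$ has many real zeros.

\begin{mainprop}\label{LINE}
Let $a,b\in\R$, $\tau>0$, $\lambda\ge1$ and $0\le\chi\in C_0^\infty(-\frac12,\frac12)$. Let $f$ be holomorphic near the closed unit disc and real on $[-1,1]$, with only simple zeros in $[-1,1]$. Suppose that $|f(x+iy)|\le e^{\lambda(ax+\tau|y|)}$ on the disc, and put $\epsilon=\int_{-1}^1(ax-\lambda^{-1}\log|f|)\,dx$. Then
$$\frac1{\lambda^2}\pv\!\int\chi\frac{f''}f\,dx\ge(a^2-b^2)\int\chi\,dx-\frac{2\pi(\tau-b)}\lambda\sum_{f(x)=0}\chi(x)-C\Big(\epsilon+\epsilon^2+\frac1\lambda\Big),$$
where $C$ depends only on upper bounds for $|a|$, $|b|$, $\tau$ and $\|\chi\|_{C^6}$.
\end{mainprop}

For the upper bound on $c_n$ we show that a nearly constant eigenfunction has a small nodal set, and that such eigenfunctions exist.

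\begin{mainprop}\label{COUNT}
If $u\not\equiv0$ is a real trigonometric polynomial on $\T^n$ with frequencies $|\xi|\le\lambda$, then, with an absolute constant $C$,
$$\hcal^{n-1}(\ncal_u)\le C\lambda\sqrt n\int_{\T^n}\log(1+|u-1|)\,dV.$$
\end{mainprop}

\begin{mainprop}\label{FLAT}
There is an absolute constant $C$ such that, for all large $n$, the torus $\T^n$ has a real eigenfunction $u$ with nonzero eigenvalue and
$$\frac1{\Vol(\T^n)}\int_{\T^n}\log(1+|u-1|)\,dV\le\frac{(\log n)^C}n.$$
\end{mainprop}

Theorem \ref{MAIN} follows. Integrating Theorem \ref{LOCAL} over the center of the ball gives $c_n\ge\kappa_n$. For large $n$ the upper bound comes from applying Proposition \ref{COUNT} to $u(kx)$, $k=1,2,\dots$, with $u$ as in Proposition \ref{FLAT}. For the remaining $n$ it comes from $c_n\le1/\pi$.

\subsection{Results and ideas taken from elsewhere}
Theorem \ref{LOCAL} uses two known results, only to obtain compactness. Their constants do not enter $\kappa_n$.

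\smallskip
\noindent{\bf (W)} (Wang \cite[Theorem 1.3]{W}, rescaled.) If $h\not\equiv0$ is harmonic in $B(p,8r)\subset\R^{n+1}$, then
$$\log\frac{\sup_{B(p,2r)}|h|}{\sup_{B(p,r)}|h|}\le C(n)\big(1+r^{-n}\hcal^n(\ncal_h\cap B(p,4r))\big).$$

\noindent{\bf (L)} (Logunov \cite{L}.) Each point of a smooth Riemannian $(n+1)$-manifold has a neighborhood $U$ with the following property. For every $A$ there is $A'$ such that, if $h$ is harmonic in $U\supset B(p,8r)$ and $\hcal^n(\ncal_h\cap B(p,8r))\le Ar^n$, then $\sup_{B(p,2r)}|h|\le A'\sup_{B(p,r)}|h|$.
\smallskip

To obtain (L), suppose that the frequency of $h$ on $B(p,4r)$ is large. By \cite[Proposition 6.1]{L}, for some $N$ at least a tenth of this frequency, $B(p,8r)$ contains $[\sqrt N]^n2^{c\log N/\log\log N}$ disjoint balls of radius $4r/\sqrt N$ centered at zeros. By the scale-invariant form of \cite[Theorem 1.2]{L}, each carries nodal measure at least $c(r/\sqrt N)^n$. So $A$ bounds the frequency, and hence the doubling ratio.

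Reflecting the zeros of a restriction to a line into one half-plane, as we do in \S\ref{LOWER}, is also a step in \cite[Lemma 2.1]{W}. The construction in \S\ref{CONSTR} adapts several classical devices: two-scale expansions, Runge's displacement of singularities, the Cauchy--Kovalevskaya theorem in Ovsyannikov's form \cite{Ov}, superoscillation \cite{B}, and the approximation of Hermite polynomials by symmetric functions \cite{DM}.

\section{\label{LOWER}Proof of Proposition \ref{LINE} and Theorem \ref{LOCAL}}

\begin{proof}[Proof of Proposition \ref{LINE}]
Let $D^+$ be the open upper half-disc and let
$$B(z)=\prod_w\frac{(z-w)(1-zw)}{(z-\bar w)(1-z\bar w)},$$
where $w$ runs over the zeros of $f$ in $D^+$, with multiplicity. Then $|B|=1$ on $\partial D^+$ and $|B|\le1$ inside. On $(-1,1)$ we thus have $B=e^{i\vartheta}$ with $p:=\vartheta'/\lambda\ge0$. Put $\tilde f=f/B$. By the maximum principle,
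$$H=ax+\tau y-\lambda^{-1}\log|\tilde f|$$
is a nonnegative harmonic function in $D^+$. Write $H=H_1+H_2$, where $H_1$ is the Poisson integral in $D^+$ of the boundary values on $(-1,1)$. Comparison with the half-plane gives $0\le H_1\le\epsilon/(\pi y)$.

The function $H_2\ge0$ vanishes on $(-1,1)$, so it extends to the disc as $\sum_{k\ge1}h_kr^k\sin k\theta$. Since $|\sin k\theta|\le k\sin\theta$ on $(0,\pi)$, we have $|h_k|\le kh_1$. Also $|H_2|\le h:=ax+\tau|y|-\lambda^{-1}\log|f|$. Choose a real $x_0$ with $|x_0|\le\frac14$ and $h(x_0)\le2\epsilon$. As $\log|f|$ is subharmonic, the mean of $h$ over $|z-x_0|<\frac12$ is at most $2\epsilon+\tau$. Hence $h_1\le C(1+\epsilon)$, and each derivative of $H_2$ is $O(1+\epsilon)$ on $|z|\le\frac34$.

Set $G=\lambda^{-1}\tilde f'/\tilde f$ and $G_0=a-i\tau-2\partial_zH_2$. On the real axis $G_0=a-i\sigma$, where $\sigma=\tau-\partial_yH_2\le\tau$. On the rectangle $|x|\le\frac12$, $0<y\le\frac14$ we have $|G-G_0|=|\nabla H_1|\le C\epsilon y^{-2}$. If $F$ is holomorphic there and $|F|\le y^{-4}$, then $F$ has a bounded fifth primitive, so $|\int\psi F(x+i0)|\le C\|\psi\|_{C^5}$ for $\psi\in C_0^\infty(-\frac12,\frac12)$. With $\mathcal E=\epsilon+\epsilon^2+\lambda^{-1}$, it follows that
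\begin{align}
\re\int\chi\,(G^2+G'/\lambda)(x+i0)&=\int\chi(a^2-\sigma^2)+O(\mathcal E),\label{A1}\\
-\im\int\chi(\sigma-b)\,G(x+i0)&=\int\chi(\sigma-b)\sigma+O(\mathcal E).\label{A2}
\end{align}

Let $\nu=\lambda^{-1}\sum_{f(x)=0}\delta_x$. From $\tilde f=fe^{-i\vartheta}$ and $(f'/f)(x+i0)=\pv f'/f-i\pi\lambda\nu$ we get
$$-\im G(x+i0)=p+\pi\nu,\qquad\re(G^2+G'/\lambda)(x+i0)=\lambda^{-2}\pv\frac{f''}f-2\pi p\nu-p^2.$$
In \eqref{A1} we use $p\nu\ge0$ and $p^2\ge2p(\sigma-b)-(\sigma-b)^2$, and then eliminate $p$ by \eqref{A2}. Since $-\sigma^2+2\sigma(\sigma-b)-(\sigma-b)^2=-b^2$, the result is
$$\lambda^{-2}\pv\!\int\chi\frac{f''}f\ge(a^2-b^2)\int\chi-2\pi\int\chi(\sigma-b)\,d\nu-C\mathcal E.$$
The proposition follows because $\sigma\le\tau$.
\end{proof}

\subsection{Solutions with an exponential profile}
For real solutions $u_j\not\equiv0$ of $(\Delta+\lambda_j^2)u_j=0$ in a Euclidean ball, write
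$$m_j(B)=\lambda_j^{-1}\log\sup_B|u_j|,\qquad\nu_j=\lambda_j^{-1}\hcal^{n-1}|_{\ncal_{u_j}}.$$
We use the standard fact that $\{u_j=|\nabla u_j|=0\}$ is $\hcal^{n-1}$-null.

\begin{lem}\label{PROFILE}
Let the $u_j$ be defined in $B(0,10)$, with $\lambda_j\to\infty$. Suppose that $\nu_j\to\theta\,dx$ weakly for a constant $\theta$, and that for some $v\in\R^n$ we have $m_j(B)\to\sup_{x\in B}v\cdot x$ for every ball $B\Subset B(0,10)$. Then $\theta\ge\kappa_n$.
\end{lem}

\begin{proof}
Put $\tau=\sqrt{1+|v|^2}$ and drop the index $j$. Covering by small balls gives $|u|\le e^{\lambda(v\cdot x+o(1))}$ uniformly on $B(0,9)$. So the harmonic function $e^{\lambda t}u(x)$ is at most $e^{\lambda(v\cdot x+\tau r+o(1))}$ in modulus on the ball of radius $r\le2$ about $(x,0)$, for $|x|\le4$. Expand it there in homogeneous harmonic polynomials $P_k$, with $r$ slightly larger than $|y|$. Since $u(x+iy)=\sum i^kP_k(y,0)$, we may multiply $u$ by a constant $e^{-o(\lambda)}$ so that
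\begin{equation}\label{TYPE}
|u(x+iy)|\le\tfrac12e^{\lambda(v\cdot x+\tau|y|)},\qquad|x|\le4,\ |y|\le1.
\end{equation}

Next, $h=v\cdot x-\lambda^{-1}\log|u|$ tends to $0$ in $L^2(B(0,2))$. To see this, let $B$ be a ball of small radius $r$ meeting $B(0,2)$, and let $x_0$ maximize $|u|$ on $\bar B$. For a unit vector $e$ and large $j$, the function $F(z)=u(x_0+rze)/u(x_0)$ is bounded by $e^{C\lambda r}$ on $|z|\le8$. Factoring out its zeros and using the inequalities of Jensen and Harnack gives $\int_0^2\log^2|F|\le C(\lambda r)^2$. In polar coordinates about $x_0$ this yields $\limsup\int_Bh^2\le Cr^2\Vol(B)$. Now sum over a cover and let $r\to0$.

Fix $0\le\chi\in C_0^\infty(B(0,\frac12))$ with integral $1$. For $e\in S^{n-1}$ and $x\in e^\perp$, $|x|<\frac12$, put $f(t)=u(x+te)$. By Sard's theorem, $f$ is nonconstant with simple zeros for almost all $(x,e)$. Let $I(x,e)=\pv\int\chi(x+te)f''/f\,dt$. We claim that
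\begin{equation}\label{FUB}
\iint I(x,e)\,dx\,de\le-\lambda^2/n,
\end{equation}
where $de$ has mass one.

Let $\eta_\delta(c)=\delta^{-1}\eta(c/\delta)$, with $\eta$ a smooth probability density of compact support, and let $\Psi_\delta=\eta_\delta*\pv\frac1s$. The push-forward of $\chi f''dt$ by $f$ has a density in $L^p$ for some $p>1$. So the duality formula for the Hilbert transform gives
$$I_\delta:=\int\chi f''\,\Psi_\delta(f)\,dt=\int\eta_\delta(c)\,\pv\!\int\chi\frac{f''}{f-c}\,dt\,dc.$$
In particular $I_\delta\to I$ almost everywhere. For small $c$, by \eqref{TYPE}, Proposition \ref{LINE} applies to $e^{-\lambda v\cdot x}(f-c)$ with $a=v\cdot e$ and $b=\tau$, unless $c$ is a critical value. Also $\int\eta_\delta(c)\log^2|s-c|\,dc\le C(1+\log^2|s|)$. Hence $I_\delta\ge-C_j(1+\int_{-1}^1h(x+te)^2dt)$, an integrable bound independent of $\delta$. Finally,
$$\iint I_\delta\,dx\,de=\frac1n\int\chi\,\Psi_\delta(u)\Delta u=-\frac{\lambda^2}n\int\chi\,u\Psi_\delta(u)\longrightarrow-\frac{\lambda^2}n,$$
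because $s\Psi_\delta(s)\to1$ boundedly for $s\neq0$. Fatou's lemma proves \eqref{FUB}.

Now apply Proposition \ref{LINE} to $e^{-\lambda v\cdot x}f$ with any fixed $b$, integrate over $(x,e)$, and let $j\to\infty$. The error terms disappear because $h\to0$ in $L^2$. By Crofton's formula and \eqref{FUB},
$$-\frac1n\ge\frac{|v|^2}n-b^2-2\pi(\tau-b)\beta_n\theta.$$
Take $b=\tau(1-\sqrt{1-1/n})$. Then $\tau^2/n-b^2=2b(\tau-b)$, so $\pi\beta_n\theta\ge b$. Thus $\theta\ge\tau\kappa_n\ge\kappa_n$.
\end{proof}

\subsection{General Euclidean solutions}

\begin{lem}\label{EUCL}
Let $\epsilon>0$. If $R$ is large in terms of $n$ and $\epsilon$, then every real solution $u\not\equiv0$ of $\Delta u+u=0$ in $B(0,R)$ has $\hcal^{n-1}(\ncal_u)\ge(\kappa_n-\epsilon)\Vol(B(0,R))$.
\end{lem}

\begin{proof}
Otherwise there are solutions $u_j$ in the unit ball $B_1$, with $\lambda_j\to\infty$, such that $\nu_j\to\nu$ weakly and $\nu(B_1)<\kappa_n\Vol(B_1)$. We shall produce a sequence contradicting Lemma \ref{PROFILE}.

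Applied to $e^{\lambda_jt}u_j$, (W) gives, for $B(x,8r)\subset B_1$,
\begin{equation}\label{DOUB}
m_j(B(x,2r))-m_j(B(x,r))\le C\big(r+\lambda_j^{-1}+r^{1-n}\nu_j(B(x,4r))\big).
\end{equation}
Normalize $m_j(B(0,\frac12))=0$. Chains of balls show that $m_j(B)$ is bounded for each $B\Subset B_1$. Pass to a subsequence along which it converges for all rational balls, and let $\Phi(x)$ be the infimum of these limits over the open rational balls containing $x$. Then $\Phi$ is upper semicontinuous, and by compactness
\begin{equation}\label{SAND}
\sup_B\Phi\le\liminf m_j(B)\le\limsup m_j(B)\le\max_{\bar B}\Phi\qquad(B\Subset B_1).
\end{equation}
For almost every $x$ we have $\nu(B(x,r))\le C_xr^n$. Let $j\to\infty$ in \eqref{DOUB}, sum over dyadic radii and use \eqref{SAND}. At such $x$ we find that $\Phi(x)$ is finite and $\Phi(y)\le\Phi(x)+C'_x|y-x|$ for $y$ near $x$.

The density $\theta(x)$ of $\nu$ is less than $\kappa_n$ on a subset of positive measure of some ball $B_0\Subset B_1$. The Lipschitz functions $\Phi_k(x)=\sup_{y\in B_0}(\Phi(y)-k|x-y|)$ majorize $\Phi$ on $B_0$, and the sets $\{\Phi_k=\Phi\}$ cover almost all of $B_0$. So we can choose $k$ and a density point $x$ of $\{\Phi_k=\Phi\}$ such that $\Phi_k$ has a gradient $v$ at $x$, and $x$ is a Lebesgue point of $\nu$ with $\theta(x)<\kappa_n$. For every open or closed ball $B$, as $r\to0$,
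$$r^{-1}\Big(\sup_{x+rB}\Phi-\Phi(x)\Big)\to\sup_{z\in B}v\cdot z,\qquad r^{-n}\nu(x+rB)\to\theta(x)\Vol(B).$$
Let $r_j\to0$ slowly enough. By \eqref{SAND}, the functions $e^{-\lambda_j\Phi(x)}u_j(x+r_jz)$, with frequencies $r_j\lambda_j$, satisfy the hypotheses of Lemma \ref{PROFILE} with $\theta=\theta(x)<\kappa_n$. This is a contradiction.
\end{proof}

\subsection{Lower bounds on $\hcal^{n-1}(\ncal_{\phi_\lambda})$}

\begin{proof}[Proof of Theorem \ref{LOCAL}]
Take $R$ from Lemma \ref{EUCL} for $\epsilon/2$. Suppose that the inequality fails on balls $B(x_j,R/\lambda_j)$ with $\lambda_j\to\infty$. We may assume that $x_j$ converges. Put $u_j(z)=\phi_{\lambda_j}(\exp_{x_j}(z/\lambda_j))$ for $|z|<R$, normalized by $\sup_{|z|\le R/2}|u_j|=1$.

The rescaled nodal measures are bounded. Applying (L) to $e^{\lambda_jt}\phi_{\lambda_j}$ on $M\times\R$ bounds the doubling ratio of $u_j$ on each fixed ball $B(z,r)$ with $B(z,9r)\subset B(0,R)$. By chains of balls and elliptic estimates, a subsequence converges in $C^1_{loc}$ to a solution $u\not\equiv0$ of $\Delta u+u=0$. Near each regular zero of $u$ the nodal sets converge as $C^1$ graphs. Therefore $\hcal^{n-1}(\ncal_u)\le(\kappa_n-\epsilon)\Vol(B(0,R))$, contrary to Lemma \ref{EUCL}.
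\end{proof}

\section{Proof of Proposition \ref{COUNT}}

Let $f\not\equiv0$ be a real periodic trigonometric polynomial on $\R$ with frequencies in $[-1,1]$, and let $h=\log(1+|f-1|)$. We first show that the mean number of real zeros of $f$ per unit length is at most $C$ times the mean of $h$.

The function $\log(|e^{iz}|+|e^{iz}(f(z)-1)|)$ is subharmonic and bounded above in the upper half-plane. So $h(t+is)\le|s|+(P_{|s|}*h)(t)$, where $P$ is the Poisson kernel. The function $h$ is itself subharmonic, and averaging over discs gives
$$\sup_{|z-t|\le r}h(z)\le C(r+h^*(t))\qquad(t\in\R,\ r>0),$$
where $h^*$ is the Hardy--Littlewood maximal function. Let $O=\{h^*>c\}$ with $c$ a small absolute constant. If $t\notin O$, then $|f-1|\le\frac12$ within distance $c$ of $t$. Together with Jensen's formula, this shows that $f$ has at most $Cr$ zeros within distance $r$ of $t$, for every $r>0$. Thus all real zeros lie in $O$, and a bounded component $I$ of $O$ contains at most $C|I|$ of them. If $O=\R$ we use instead that the density of zeros is at most $1/\pi$. The weak type maximal inequality now proves the assertion.

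Apply it, after rescaling, on the closed geodesics in a rational direction $e$. If $\nu$ denotes the unit normal of $\ncal_u$, we get
$$\int_{\ncal_u}|\nu\cdot e|\,d\hcal^{n-1}\le C\lambda\int_{\T^n}\log(1+|u-1|)\,dV.$$
By continuity this holds for all unit vectors $e$. Average over $e$ and use $\beta_n\ge c/\sqrt n$. \qed

\section{\label{CONSTR}Proof of Proposition \ref{FLAT}}

We solve $\lcal u=0$, where $\lcal=\Delta+1$, on a product of large tori. We begin with a function of low frequency which is close to $1$ and solves the equation approximately at most points (\S\ref{FIRST}). Adding variables, we make the error at those points extremely small (\S\ref{CORR}). Adding more variables, we move the whole spectrum onto the unit sphere (\S\ref{EXACT}). The last two steps hardly change the values at most points.

\subsection{Notation and preliminaries}
Let $A$ be a large absolute constant and let $n$ be large. Let $T$ be the least power of $4$ exceeding $(\log n)^A$, and let $d=T^S$ be the largest power of $T$ with $T^{23}d\le n$. Put
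$$m=T^{10},\quad Y=T^{11}d,\quad Q=T^{12}d,\quad\Lambda=T^{-17}\sqrt d,\quad\alpha=T^{-30}\sqrt d.$$
The constants $c,C$ are absolute. The letter $\ell$ denotes powers $(\log d)^C$, with exponents independent of $A$. Only finitely many exponents occur, and we fix $A$ so that always $\ell\le T^{1/10}$. Note that $S\le\log d$, and that any fixed power of $T$ is $d^{o(1)}$.

In this section tori carry normalized measure. On each factor we impose a bounded number of conditions, each failing on a set of measure at most $d^{-10}$. A point is \emph{typical} if it satisfies all the conditions imposed so far. Functions may be complex valued, and $\|F\|=\sum|\hat F(\xi)|$. Balls are complex Euclidean balls.

We need two elementary estimates. If $F$ is holomorphic and bounded by $1$ on $\{|z|<r\}\subset\C^k$, then
\begin{equation}\label{CAUCHY}
|\Delta F(z)|\le C\Big(\frac1{\delta^2}+\frac k{r\delta}\Big),\qquad|z|<r-\delta.
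\end{equation}
Indeed, $k-2$ vectors of a real orthonormal basis can be taken orthogonal to $\re z$ and $\im z$, and in those directions Cauchy's estimate applies on discs of radius $\sqrt{r\delta}$. Secondly, if a trigonometric polynomial $F$ on $(\R/2\pi R\Z)^k$ is bounded by $1$ on $|\im x|\le R/2$, then $|\hat F(\xi)|\le e^{-R|\xi|/2}$. Hence
\begin{equation}\label{FOUR}
\sum_{|\xi|\ge s}|\hat F(\xi)|e^{R|\xi|/4}\le(Ck)^ke^{-Rs/8}\qquad(s\ge0).
\end{equation}
This also controls powers of $\Delta$, since $|\xi|^{2i}\le(8i/R)^{2i}e^{R|\xi|/4}$.

\begin{lem}\label{RANDOM}
For $k=m$ and $k=d$ there is a real trigonometric polynomial $y_k$ on $\T^k$ such that $y_k$, its gradient and the operator norm of its Hessian are at most $\ell$ on $|\im\theta|\le1$, and
\begin{equation}\label{TYP}
|y_k|+\big||\nabla y_k|^2-1\big|\le k^{-1/2}\log d
\end{equation}
outside a subset of $\T^k$ of measure $d^{-20}$.
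\end{lem}

\begin{proof}
Take independent standard Gaussians $a_I$, $I\subset\{1,\dots,k\}$, and set
$$y=k^{-1/2}\sum_Ia_I\prod_{i\in I}\cos\theta_i\prod_{i\notin I}\sin\theta_i.$$
At each real point, $y,\partial_1y,\dots,\partial_ky$ are independent Gaussians of variance $1/k$. So \eqref{TYP} fails on a set of expected measure at most $e^{-c\log^2d}$. On $|\im\theta|\le3$ we have $\mathbb E|y|^2=k^{-1}\prod\cosh(2\im\theta_i)\le C/k$. The sub-mean value inequality on unit balls of $\C^k$ gives
$$\mathbb E\sup_{|\im\theta|\le2}|y|^p\le(Ck)^k(Cp/k)^{p/2}.$$
With $p=k\log k$, the supremum is at most $C\sqrt{\log k}$ with probability at least $\frac12$. Markov's inequality and Cauchy's estimates finish the proof.
\end{proof}

The next lemma solves $(\dcal+\mu)W=1$ approximately near a hypersurface $\{y=0\}$. Let $\dcal$ be a second order operator with entire coefficients and let $y$ be entire. Put $\bcal=[\dcal,y]$ and $\eta=1-\frac12[\bcal,y]$. For $\dcal=\Delta$ these are $2\nabla y\cdot\nabla+\Delta y$ and $1-\nabla y\cdot\nabla y$. On polynomials in an extra variable $t$, let $\ical=\int_0^t$ and $\kcal=\eta-\bcal\ical-(\dcal+\mu)\ical^2$. Define
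\begin{equation}\label{WDEF}
W_\mu=\Big(\ical^2\sum_{l<q}\kcal^l1\Big)\Big|_{t=y}.
\end{equation}
This is a polynomial of degree less than $q$ in $\mu\in\C$.

\begin{lem}\label{CK}
Let $\Omega_0\supset\dots\supset\Omega_q$ be domains with $|\eta|\le\frac1{100}$ on $\Omega_0$. Suppose that $\bcal$ and $\dcal$ map $H^\infty(\Omega_l)$ to $H^\infty(\Omega_{l+1})$ with norms at most $L$ and $L^2$, where $L\ge1$. Put $\Theta=100(L+|\mu|^{1/2})$. Then on $\Omega_q$,
$$|W_\mu|\le e^{\Theta|y|},\qquad|1-(\dcal+\mu)W_\mu|\le e^{\Theta|y|-3q}.$$
\end{lem}

\begin{proof}
By the chain rule, $\dcal+\mu$ acts before the substitution $t=y$ as $(1-\eta)\partial_t^2+\bcal\partial_t+\dcal+\mu$. Its composition with $\ical^2$ is $1-\kcal$. So $1-(\dcal+\mu)W_\mu=(\kcal^q1)|_{t=y}$. Give $\sum U_jt^j/j!$ the norms $\sum\Theta^{-j}\sup_{\Omega_l}|U_j|$. Then $\ical$ has norm $1/\Theta$, so $\kcal$ has norm at most $\frac3{100}<e^{-3}$ from one domain to the next. Substituting $t=y$ costs at most a factor $e^{\Theta|y|}$.
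\end{proof}

\subsection{Superoscillation}
Let $X=(\R/2\pi Y\Z)^{md}$, with points $x=(x_1,\dots,x_m)$, $x_a\in\R^d$. Define $\psi:X\to\R^m$ by $\psi_a(x)=Yy_d(x_a/Y)$. For a function $V(x,G)$, $G\in\C^m$, put $V^\sharp(x)=V(x,\psi(x))$. Then $\Delta V^\sharp=(\dcal V)^\sharp$, where
\begin{equation}\label{DDEF}
\dcal=\sum_a\Big(\gamma_a\partial_{G_a}^2+(2\nabla\psi_a\cdot\nabla_{x_a}+\Delta\psi_a)\partial_{G_a}\Big)+\Delta_x,\qquad\gamma_a=\nabla\psi_a\cdot\nabla\psi_a.
\end{equation}
Call $x^0\in X$ \emph{good} if every $x^0_a/Y$ satisfies \eqref{TYP}. We require typical points to be good. Fix a good point and let $G^0=\psi(x^0)$. Then $\Lambda|G^0|\le d$, and on $|x-x^0|\le2d$ we have
$$|\gamma_a-1|\le\frac\ell{mT},\qquad|\nabla\psi_a|\le2,\qquad|\Delta\psi_a|\le1.$$

Let $h\ge m$, $d\le\varrho\le2d$ and $b\le\min(h/m,T^{-11}d)$. For $0\le l\le h/2$ put
\begin{equation}\label{OMEGA}
\Omega_l=\{|x-x^0|<(1-l/h)\varrho,\ |G-G^0|<(1-l/h)b\}.
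\end{equation}
Apply \eqref{CAUCHY} to $\Delta_G$ and $\Delta_x$, and the ordinary Cauchy estimates to the other terms of $\dcal$. The norm of $\dcal:H^\infty(\Omega_l)\to H^\infty(\Omega_{l+1})$ is then at most
\begin{equation}\label{STEP}
C\Big(\frac{h^2+mh}{b^2}+\frac{mh^2}{bd}+\frac{mh}b+\frac{h^2+mdh}{d^2}\Big)\le C'\Big(\frac hb\Big)^2.
\end{equation}

\begin{lem}\label{DERIV}
Let $m\le K\le2d$, $L\ge\Lambda/T$ and $\delta\ge e^{-K}$. Let $V$ be entire. Suppose that, for $|x-x^0|<d$, we have $|V|\le e^{K+L|G-G^0|}$ for all $G$, and $|V|\le\delta$ for $|G-G^0|<K/L$. Then $|\Delta^iV^\sharp(x^0)|\le\delta(CL)^{2i}$ for $0\le i\le Q$.
\end{lem}

\begin{proof}
Iterate \eqref{STEP} with $\varrho=d$, $h=2\max(i,K)$ and $b=h/(2L)\le T^{30}\sqrt d$. On $\Omega_0$ we have $|V|\le\delta$ if $i\le K$, and $|V|\le e^{K+i}\le\delta e^{3i}$ if $i>K$.
\end{proof}

Let $\pcal(K)$ be the class of finite sums $V=\sum V_\xi(x)e^{i\xi\cdot G}$, with $\xi\in\R^m$ and $|\xi|\le\Lambda/T$, in which the $V_\xi$ are trigonometric polynomials on $X$ and $\sum_\xi\sup_{|\im x|\le Y/2}|V_\xi|\le e^K$. Such a $V$ satisfies the growth hypothesis of Lemma \ref{DERIV}. Although $V^\sharp$ may oscillate at a frequency close to $\sqrt d$, it can be imitated at all good points by a function of small frequency.

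\begin{lem}\label{SUPER}
There is a linear map $V\mapsto V^\flat$ such that, for $V\in\pcal(d)$, $V^\flat$ is a trigonometric polynomial on $X$ with frequencies at most $T^{-1/2}$ and $\|V^\flat\|\le e^{\ell md}$, and at every good point
$$|\Delta^i(V^\flat-V^\sharp)|\le e^{-d}(C\Lambda/T)^{2i},\qquad0\le i\le Q.$$
\end{lem}

\begin{proof}
Replace each $e^{i\xi\cdot G}$ by its Taylor polynomial of degree $30d$ at $G=0$, obtaining $U$. With $L=\Lambda/T$, we have $|V-U|\le e^{2d+L|G-G^0|}$. If $|G-G^0|<2d/L$, then $|\xi\cdot G|\le3d$ and $|V-U|\le e^{-2d}$. So Lemma \ref{DERIV} applies to $V-U$ with $K=2d$.

The trigonometric polynomial $U^\sharp$ is bounded by $e^{\ell d}$ on $|\im x|\le Y/2$. Let $V^\flat$ be its part with frequencies at most $T^{-1/2}$. By \eqref{FOUR}, $\|V^\flat\|\le e^{\ell md}$. Since $YT^{-1/2}=T^{1/2}md$, the same estimate gives $|\Delta^i(U^\sharp-V^\flat)|\le e^{-2d}(8T)^{2i}$ for $i\le Q$.
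\end{proof}

\subsection{\label{FIRST}The first approximation}

\begin{lem}\label{START}
There is a trigonometric polynomial $F_1$ on $X$, with frequencies at most $T^{-1/2}$ and $\|F_1\|\le e^{\ell md}$, such that the integral of $|F_1-1|$ over the typical points is at most $\ell\alpha^{-2}$. At typical points $|F_1|\le e^{\ell m}$ and
$$|\lcal^{i+1}F_1|\le e^{-m/7}(\Lambda^2/T)^i,\qquad0\le i<Q.$$
\end{lem}

\begin{proof}
Use the variable $\theta=\theta_*+\alpha G$, with $\theta_*\in\T^m$ to be chosen. Write $\dcal+1=\alpha^2(\Delta_\theta+\rcal)$. The coefficients of $\rcal$ do not depend on $\theta$. With $\sigma=\prod_a(1+\cos\theta_a)$, define
$$V=1+\alpha^{-2}\Delta_\theta^{-1}\sum_{l<m}(-\rcal\Delta_\theta^{-1})^l(\sigma-1).$$
All terms of the sum have $\theta$-frequencies in $\{0,\pm1\}^m\setminus\{0\}$, and
\begin{equation}\label{RES}
(\dcal+1)V=\sigma-(-\rcal\Delta_\theta^{-1})^m(\sigma-1).
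\end{equation}

On functions with these frequencies, $\partial_{\theta_a}$ is half the difference of the translations by $\pm\pi/2$, so its $L^1(\T^m)$ norm is at most $1$. If $p_t$ is the heat kernel, the $L^1$ norm of $\Delta_\theta^{-1}$ is at most $\int_0^\infty\|p_t-1\|_{L^1}dt\le C\log m$. Let $x^0$ be good, and use the norms $\sup_{|x-x^0|<r}\|\cdot\|_{L^1(d\theta)}$, decreasing $r$ from $2d$ to $d$ in $m$ equal steps. The term $\sum(\gamma_a-1)\partial_{\theta_a}^2$ of $\rcal$ has norm at most $\ell/T$, and the remaining terms have norm $O(m/\alpha)$. So $\rcal\Delta_\theta^{-1}$ has norm at most $\ell/T$ at each step. Consequently
\begin{equation}\label{L1}
\|V(x^0,\cdot)-1\|_{L^1(\T^m)}\le\ell\alpha^{-2},
\end{equation}
and for $|x-x^0|<d$ the last term of \eqref{RES} has fewer than $3^m$ Fourier coefficients in $\theta$, each at most $2(\ell/T)^m$.

The mean of $\log(1.1+\cos t)$ is $\log\frac{1.1+\sqrt{0.21}}2<-0.24$. By Hoeffding's inequality, $\prod(1.1+\cos\theta^0_a)\le e^{-m/5}$ for all $\theta^0$ outside a set of measure $e^{-cm}$. For such $\theta^0$, the right side of \eqref{RES} is at most $e^{-m/6}$ in modulus on $|x-x^0|<d$, $|\theta-\theta^0|<\frac1{20}$. By Fubini's theorem, Markov's inequality and \eqref{L1}, we can choose $\theta_*$ so that $\theta^0=\theta_*+\alpha\psi(x^0)$ has this property for typical $x^0$, and so that the integral of $|V^\sharp-1|$ over the good points is at most $\ell\alpha^{-2}$.

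Shrink the tube $|\im x|\le Y$ to $|\im x|\le Y/2$ in $m+1$ steps. Each application of $\rcal$ costs at most a factor $d^C$, so $V$ and $(\dcal+1)V$ lie in $\pcal(\ell m)$. Apply Lemma \ref{DERIV} to $(\dcal+1)V$ with $K=\ell m$ and $L=\Lambda/T$, noting that $K/L\le1/(20\alpha)$. By Lemma \ref{SUPER}, $F_1=V^\flat$ has the stated properties.
\end{proof}

\subsection{\label{CORR}Reducing the error}
Let $F$ be a trigonometric polynomial on some torus. Let $w_\mu=\sum_{k<q}\mu^kw_k$, where the $w_k$ are trigonometric polynomials on a new torus, and write
$$\rho_\mu=1-(\Delta+\mu)w_\mu=\sum_{k\le q}\mu^k\rho_k.$$
On the product of the two tori,
\begin{equation}\label{UPDATE}
F'=F-\sum_kw_k\,\lcal^{k+1}F\qquad\text{satisfies}\qquad\lcal F'=\sum_k\rho_k\,\lcal^{k+1}F.
\end{equation}

\begin{lem}\label{FAST}
For each integer $q$ with $m\le q\le d/T$ there is such a $w_\mu$ on $X$, with frequencies at most $T^{-1/2}$ and $\sum\|w_k\|\le e^{\ell md}$, such that at typical points
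\begin{align*}
|w_\mu|&\le e^{\ell q/T^2}&&(|\mu|\le2T^2\Lambda^2),\\
|\Delta^i\rho_\mu|&\le\min\big(e^{-q}(\ell\Lambda)^{2i},\ e^{\ell q}(\Lambda^2/T)^i\big)&&(|\mu|\le2\Lambda^2,\ i<Q).
\end{align*}
\end{lem}

\begin{proof}
Put $b=q/\Lambda$, $R=T^2b$ and $y(G)=Ry_m(\theta_*+G/R)$. By Fubini's theorem we can choose $\theta_*$ so that $\theta_*+\psi(x^0)/R$ satisfies \eqref{TYP} for typical $x^0$. Define $W_\mu$ by \eqref{WDEF}, with $\dcal$ as in \eqref{DDEF}.

At a typical point take the domains \eqref{OMEGA} with $h=2q$ and $\varrho=2d$. Writing $y_a=\partial_{G_a}y$, we have
$$\eta=1-\sum_a\gamma_ay_a^2,\qquad\bcal=\sum_a\big(2\gamma_ay_a\partial_{G_a}+\gamma_ay_{aa}+2y_a\nabla\psi_a\cdot\nabla_{x_a}+y_a\Delta\psi_a\big).$$
The Hessian of $y$ has norm at most $\ell/R$. So on $\Omega_0$ we have $|\eta|\le\ell/T^2$ and $|y|\le\ell bT^{-3}+2|G-G^0|$. By \eqref{STEP} and Cauchy's estimates, Lemma \ref{CK} applies with $L=C\Lambda$. It gives $|W_\mu(x^0,G^0)|\le e^{\ell q/T^2}$ for $|\mu|\le2T^2\Lambda^2$. For $|\mu|\le2\Lambda^2$ it gives
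\begin{equation}\label{SMALL}
|1-(\dcal+\mu)W_\mu|\le e^{-2q}\qquad\text{on }|x-x^0|<d,\ |G-G^0|<cb.
\end{equation}

For a global bound, shrink the tube $|\im x|\le Y$, $|\im G|\le R$ to $|\im x|\le3Y/4$, $|\im G|\le R/2$ in $q$ steps. For $|\mu|\le2T^2\Lambda^2$, each application of $\kcal$ and each power of $y$ costs at most $d^C$. Hence $|W_\mu|\le e^{\ell q}$ on the smaller tube. Remove the $G$-frequencies larger than $\Lambda/T=Tq/R$, and call the result $V_\mu$. By \eqref{FOUR}, this changes $W_\mu$ by at most $e^{-Tq/9}$ on $|\im G|\le R/4$. So \eqref{SMALL} holds for $V_\mu$ up to a factor $2$, and both $V_\mu$ and $1-(\dcal+\mu)V_\mu$ lie in $\pcal(K)$ with $K=\ell q\le d$.

Apply Lemma \ref{DERIV} to $1-(\dcal+\mu)V_\mu$ twice: with $L=K/(cb)$ and $\delta=2e^{-2q}$, and with $L=\Lambda/T$ and $\delta=e^{2K}$. By Lemma \ref{SUPER} and Cauchy's estimates in $\mu$, the function $w_\mu=V_\mu^\flat$ is as required.
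\end{proof}

\begin{lem}\label{APPROX}
There is a trigonometric polynomial $F$, on the product of $X$ with another torus, with these properties. The total dimension is at most $Smd$, the periods are $2\pi Y$ or $2\pi T^2Y$, the frequencies satisfy $|\xi|^2\le\frac12$, and $\|F\|\le e^{\ell Y}$. At typical points $|F-F_1|\le d^{-5}$ and
$$|\lcal^iF|\le e^{-Y}T^i\qquad\text{for all }i\ge1.$$
\end{lem}

\begin{proof}
Let $q_s=mT^{s-1}$ for $1\le s\le S-10$, so that the last value is $d/T$. Obtain $F_{s+1}$ from $F_s$ by \eqref{UPDATE} and Lemma \ref{FAST}, with $q=q_{s+1}$ and a new copy of $X$. We claim that at typical points, for $i<Q-2q_s$,
\begin{equation}\label{IND}
|\lcal^{i+1}F_s|\le e^{-q_s/7}(T\Lambda)^{2i},\qquad|\lcal^{i+1}F_s|\le e^{Tq_s/2}(s\Lambda^2/T)^i.
\end{equation}
For $s=1$ this follows from Lemma \ref{START}. Assume it for $s$, and put $q=Tq_s$. By \eqref{UPDATE},
\begin{equation}\label{BINOM}
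\lcal^{i+1}F_{s+1}=\sum_{k\le q}\sum_{j\le i}\binom ij\,\Delta^j\rho_k\ \lcal^{i-j+k+1}F_s.
\end{equation}
Cauchy's estimates in $\mu$ bound $|\Delta^j\rho_k|$ by $(2\Lambda^2)^{-k}$ times the minimum in Lemma \ref{FAST}. Using the second inequality of \eqref{IND} and $s\le T$, we get
$$|\lcal^{i+1}F_{s+1}|\le2e^{q/2}\min\big(e^{-q}(\ell\Lambda)^{2i},\ e^{\ell q}((s+1)\Lambda^2/T)^i\big).$$
This proves \eqref{IND} for $s+1$. The first inequality of \eqref{IND} gives in the same way
$$|F_{s+1}-F_s|\le2e^{\ell q/T^2-q/(7T)}\le e^{-m/8}.$$
All frequencies satisfy $|\xi|^2\le S/T$, so $\lcal$ does not increase $\|\cdot\|$. The last function $F_*$ of the sequence therefore has $\|F_*\|\le e^{\ell md}\le e^{Y/2}$.

We make one more correction. Take $q=Y$, $R=T^2Y$, $\dcal=\Delta$ and $y(x)=Ry_d(x/R)$ on $(\R/2\pi R\Z)^d$, and define $W_\mu$ by \eqref{WDEF}. Require a typical point $x^0$ to satisfy \eqref{TYP} at $x^0/R$, and let $\Omega_l$ be the ball about $x^0$ of radius $q-l/2$. By \eqref{CAUCHY}, Lemma \ref{CK} applies with $L=C$. Since $|y(x^0)|\le\ell T^{13}\sqrt d$, it gives $|W_\mu(x^0)|\le e^{\ell d/T^3}$ for $|\mu|\le2T^2\Lambda^2$. For $|\mu|\le2$ it gives $|1-(\Delta+\mu)W_\mu|\le e^{-2q}$ on the ball of radius $cq$. As before, $|W_\mu|\le e^{\ell q}$ on $|\im x|\le R/2$. Let $w_\mu$ be the part of $W_\mu$ with frequencies at most $1/T$. Iterating \eqref{CAUCHY}, and using \eqref{FOUR} for the part removed, we obtain
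$$|\Delta^j\rho_\mu(x^0)|\le2e^{-2q}(C+Cj/q)^{2j}\qquad(|\mu|\le2,\ j\ge0).$$

Define $F$ from $F_*$ by \eqref{UPDATE}. Then $\|F\|\le e^{\ell Y}$. Since $q\le Q/2$, the first inequality of \eqref{IND} gives $|F-F_*|\le4e^{\ell d/T^3-d/(7T)}$ at typical points. In \eqref{BINOM} we now use $|\lcal^iF_*|\le e^{Y/2}$, valid for all $i$, and find
$$|\lcal^{i+1}F|\le e^{-Y}(C+Ci/Y)^{2i}.$$
This is the required bound when $i\le T^{1/3}Y$. For larger $i$ it follows from $|\lcal^iF|\le\|F\|$.
\end{proof}

\subsection{\label{EXACT}Exact eigenfunctions}
Put $D=TY$ and $N=T^{22}d$. We need eigenfunctions whose values at a typical point depend analytically on the eigenvalue.

\begin{lem}\label{SYM}
On $\T^N$ there are functions $E_j$, $0\le j\le8DT$, with $E_0=1$, $\Delta E_j=-2jE_j$ and $\|E_j\|\le(4N)^j$, which have the following property. At each typical point, $j\mapsto E_j$ extends to a polynomial $\zeta\mapsto E_\zeta$ with
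$$|E_\zeta|\le B:=e^{CY/T}\qquad\text{for }|\zeta|\le20DT^2.$$
\end{lem}

\begin{proof}
Define $E_j$ by
$$\Phi(s)=\frac12\sum_\pm\prod_{a=1}^N\big(1\pm2i\sqrt{s/N}\cos\theta_a\big)=\sum_jE_j\frac{s^j}{j!}.$$
Thus $E_j$ is $j!(-4/N)^j$ times the elementary symmetric polynomial of degree $2j$ in the $\cos\theta_a$, which gives the first assertions. By Hoeffding's inequality we may require $|\sum\cos\theta_a|$ and $|\sum\cos2\theta_a|$ to be at most $\sqrt N\log d$ at typical points. Let $s_0=50DT^2$. For $|s|\le s_0$, the logarithm of each product is
$$s+O\big(\sqrt{s_0}\log d+s_0^{3/2}N^{-1/2}\big)=s+O(Y/T).$$
So $e^{-s}\Phi(s)=\sum a_is^i$ with $|a_i|\le e^{CY/T}s_0^{-i}$. The polynomial
$$E_\zeta=\sum_{i\le8DT}a_i\,\zeta(\zeta-1)\cdots(\zeta-i+1)$$
takes the value $E_j$ at each $j\le8DT$. For $|\zeta|\le20DT^2$ its $i$th term is at most $2^{-i}e^{CY/T}$.
\end{proof}

We use three facts about Lagrange interpolation.

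(i) Let $h$ be holomorphic on $|\zeta-\zeta_0|\le r$. By Hermite's formula, interpolation at $k$ nodes within distance $r'$ of $\zeta_0$ reproduces $h(\zeta_0)$ with error at most $(r'/(r-r'))^k\sup|h|$.

(ii) Let $\zeta_k=5D+2Dk/Y$ for $1\le k\le Y$, and let $b_k$ be the value at $0$ of the $k$th Lagrange basis polynomial for these nodes. Then $\sum|b_k|\le(7Y)^{Y-1}/(Y-1)!\le e^{7Y}$.

(iii) For real $\zeta$, let $l_j(\zeta)$ be the values at $\zeta$ of the basis polynomials for the $2D$ integer nodes $j\in(\zeta-D,\zeta+D]$. Then $|l_j(\zeta)|\le1$, since the numerator is at most $D!(D-1)!$ and the denominator is at least this.

\begin{proof}[Proof of Proposition \ref{FLAT}]
Decompose a trigonometric polynomial as $F=\sum F_\mu$, where $\lcal F_\mu=\mu F_\mu$. Suppose that all the $\mu$ lie in $[W/2,W]$, and that at typical points
\begin{equation}\label{HYP}
|F|\le e^d,\qquad\sum_\mu|F_\mu|\le e^D,\qquad|\lcal^iF|\le e^{-Y}(TW)^i\quad(i\ge1).
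\end{equation}
By Lemmas \ref{START} and \ref{APPROX}, this holds initially with $W=1$. We show how to replace $W$ by $W/T$.

Put $\omega=W/(8DT)$ and $z=\mu/\omega$, so that $z\in[4DT,8DT]$. For every polynomial $p$, \eqref{HYP} and Cauchy's estimates give
\begin{equation}\label{DELTA}
\Big|\sum_\mu F_\mu\,p(z)-p(0)F\Big|\le e^{-Y}\sup_{|\zeta|\le16DT^2}|p(\zeta)|.
\end{equation}
Take a new copy of $\T^N$, dilated by $\sqrt{2/\omega}$, so that $\Delta E_j=-\omega jE_j$. Define
$$F'=\sum_\mu F_\mu\sum_kb_k\sum_jl_j(z-\zeta_k)E_j.$$
In each term $4D\le z-j\le8D$. So $0\le j\le8DT$, and $\lcal$ acts on the term as $\omega(z-j)\in[W/(2T),W/T]$.

At a typical point let $p_i(z)=\sum_kb_k\zeta_k^iE_{z-\zeta_k}$ for $i\ge0$. Apply (i), with the nodes of (iii), to $j\mapsto(z-j)^iE_j$ on the disc of radius $DT/2$ about $z-\zeta_k$. We obtain
$$\Big|\omega^{-i}\lcal^iF'-\sum_\mu F_\mu\,p_i(z)\Big|\le e^{D+7Y}(C/T)^{2D}B(DT)^i\le e^{-D}(DT)^i.$$
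Now apply (i), with the nodes $\zeta_k$, to $\zeta\mapsto\zeta^iE_{z-\zeta}$ on $|\zeta|\le DT$. For complex $|z|\le16DT^2$ this gives
$$|p_0(z)-E_z|\le(C/T)^YB,\qquad|p_i(z)|\le(C/T)^YB(DT)^i\quad(i\ge1).$$
Combining these estimates with \eqref{DELTA} and $E_0=1$, we find
$$|F'-F|\le e^{-Y/2},\qquad|\lcal^iF'|\le e^{-Y}W^i\quad(i\ge1).$$
This is the last condition of \eqref{HYP} for $W/T$. The sum $\sum|F_\mu|$ has grown by a factor at most $2DBe^{7Y}\le e^{8Y}$. It was initially at most $e^{\ell Y}$, and $D=TY$. So all of \eqref{HYP} persists for $S+13$ steps.

After these steps $W=T^{-S-13}$ and $\omega=\frac18(T^2Y)^{-2}$. Every eigenvalue of $\lcal$ on the torus built so far is an integer multiple of this $\omega$. So each $z$ is an integer. With one last dilated copy of $\T^N$, put
$$u=\sum_\mu F_\mu E_z.$$
Then $\lcal u=0$ exactly, and $|u-F|\le Be^{-Y}$ at typical points by \eqref{DELTA}.

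Altogether $|u-F_1|\le2d^{-5}$ outside a set of measure $O(Sd^{-10})$, while $\log\|u\|\le d^2$. By Lemma \ref{START} and $n<T^{24}d$,
$$\int\log(1+|u-1|)\le\ell\alpha^{-2}+O(d^{-5})\le\frac{T^{61}}d\le\frac{T^{85}}n.$$
The same holds for $\re u$, which is therefore not identically zero. The total dimension is at most $Smd+(S+14)N\le T^{23}d\le n$. Since $T$ is a power of $4$, each period is $2\pi$ times a power of $2$. Lift $\re u$ to a square torus, add variables on which it does not depend, and rescale to $\T^n$. As $T\le4(\log n)^A$, this proves the proposition.
\end{proof}

\section{\label{EXAMPLES}Examples}

We compare values of the ratio $\hcal^{n-1}(\ncal_{\phi_\lambda})/(\lambda\Vol(M))$.
\medskip

\noindent{\bf (i) Plane waves and products.} For $\sin\langle k,x\rangle$ on $\T^n$ the ratio is $1/\pi$. For $\prod_a\sin kx_a$ it is $\sqrt n/\pi$. The function $\sin\lambda x$ also shows that the main terms of Proposition \ref{LINE} are exact when $a=0$ and $b=\tau=1$.
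\medskip

\noindent{\bf (ii) Random spherical harmonics.} By B\'erard's computation \cite{Be}, the expected ratio is $(\pi\beta_n\sqrt n)^{-1}$, which tends to $1/\sqrt{2\pi}$. The constant $\kappa_n$ is exactly $\sqrt n-\sqrt{n-1}$ times this value. Numerically $\kappa_2>0.146$ and $\kappa_3>0.116$.
\medskip

\noindent{\bf (iii) Flat tori.} The ratio is the same for $\phi_\lambda(x)$ and $\phi_\lambda(kx)$. So Theorem \ref{LOCAL} gives $\hcal^{n-1}(\ncal_{\phi_\lambda})\ge\kappa_n\lambda\Vol(M)$ for every eigenfunction of every flat torus, with no error term. Together with Proposition \ref{COUNT}, this shows that the mean in Proposition \ref{FLAT} is always at least $c/n$. That proposition is therefore also optimal up to the logarithm. The eigenfunctions it provides are negative on a fraction at most $(\log n)^C/n$ of the torus.

\section{Potential improvements}

Theorem \ref{MAIN} leaves a gap of a power of $\log n$, and we do not know whether $\sqrt n\,c_n$ is bounded. We have not optimized the exponent $C_2$. Removing the logarithm would require a different construction, since ours uses an unbounded number of auxiliary tori. The construction also needs $n$ to be very large, so it says little about the least dimension in which plane waves fail to be extremal.

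The threshold $\lambda_0$ in Theorem \ref{LOCAL} comes from compactness and is not explicit. Proposition \ref{LINE} is quantitative, so an effective version would depend mainly on replacing the differentiation argument in Lemma \ref{EUCL} and the passage to the flat limit.

\end{document}
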